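\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage{enumerate}

\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\cf}{cf}
\newcommand{\up}{{\uparrow}}
\newcommand{\dn}{{\downarrow}}
\newcommand{\U}{\mathcal U}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{problem}[theorem]{Problem}

\title[Chain coverings and Galvin's conjecture]{Chain coverings of arbitrary posets\\ and Galvin's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a poset $P$ is a union of countably many chains if and only if neither $P$ nor its dual embeds an $\aleph_1$-Perles poset and the tree of enumerated antichains of $P$ is special. It follows that Galvin's conjecture of 1968 is equivalent to Rado's conjecture, and hence is consistent relative to a large cardinal. The characterization extends to coverings by $\kappa$ chains exactly when $\kappa^{<\kappa}=\kappa$. We also extend the theorem of Abraham and Pouzet on posets of chain covering number at least $\nu$. Their hypothesis that all antichains are finite can be weakened to the hypothesis that all antichains have cardinality less than a regular cardinal $\mu<\nu$ exactly when $\kappa^{<\mu}<\nu$ for all $\kappa<\nu$.
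\end{abstract}

\maketitle

\section{Introduction}

For a poset $P:=(V,\leq)$, let $\Cov(P)$ be its \emph{chain covering number}, the smallest cardinality of a family of chains with union $V$. Subsets of $V$ carry the induced order, $P^*$ is the dual of $P$, and $P$ \emph{embeds} $Q$ if some subset of $V$ is isomorphic to $Q$.

By Dilworth's theorem \cite{dilworth}, the only obstruction to a covering by $n$ chains, with $n$ finite, is an antichain with $n+1$ elements. Perles \cite{perles} found an obstruction of another kind in the infinite case. For an uncountable cardinal $\nu$, the set $[\nu]^2:=\{(\alpha,\beta):\alpha<\beta<\nu\}$, ordered componentwise, has only finite antichains, and yet $\Cov([\nu]^2)=\nu$. Abraham \cite{abraham} showed that a poset with only finite antichains and with uncountable covering number contains a poset resembling that of Perles, and Dorais \cite{dorais1} carried this over to all successor cardinals. Abraham and Pouzet \cite{AP} then proved that, among posets with only finite antichains, $\Cov(P)\geq\nu$ is always witnessed, up to duality, by $[\nu]^2$ when $\nu$ is a successor, and by a lexicographical sum of such posets when $\nu$ is a limit.

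The question behind these results is \emph{Galvin's conjecture} (1968, see \cite{dorais2}): every poset with uncountable covering number has a subset of cardinality $\aleph_1$ with uncountable covering number. Its restriction to interval orders is \emph{Rado's conjecture} \cite{rado}. Todor\v{c}evi\'c \cite{todorcevic1} proved that Rado's conjecture is consistent relative to a supercompact cardinal and that large cardinals are needed for this. He also proved that it is equivalent to Galvin's conjecture for posets of finite dimension (see \cite[Remark 4.6]{todorcevic3}, and \cite{dorais2} for a proof). The consistency of the full conjecture has remained open; it is recorded as such in \cite{AP,dorais2} and, recently, in \cite{honzik,salinas}.

Here we characterize the posets with uncountable covering number, with no assumption on antichains or dimension, and we deduce that the two conjectures are equivalent.

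Two definitions are needed. Let $\nu$ be an uncountable regular cardinal. We call \emph{$\nu$-Perles} a poset with elements $p(\alpha,\beta)$, for $\alpha<\beta<\nu$, such that
\begin{enumerate}[(P1)]
\item if $p(\alpha,\beta)\leq p(\alpha',\beta')$, then $\alpha\leq\alpha'$ and $\beta\leq\beta'$;
\item if $\beta<\alpha'$, then $p(\alpha,\beta)<p(\alpha',\beta')$.
\end{enumerate}
These posets include $[\nu]^2$, and they are of Perles type in the sense of \cite{dorais1}.

Next, let $T(P)$ be the set of all sequences $(t_\xi)_{\xi\leq\alpha}$ of pairwise incomparable elements of $P$, where $\alpha$ is any ordinal. Note that each of these sequences has a last term. Ordered by end-extension, $T(P)$ is a tree, the \emph{tree of enumerated antichains} of $P$. It is modelled on the trees of well-ordered chains of Kurepa \cite{kurepa} and Todor\v{c}evi\'c \cite{todorcevic2}. A tree $T$ is \emph{$\kappa$-special} if some map $f:T\to\kappa$ takes distinct values on distinct comparable nodes. \emph{Special} means $\aleph_0$-special.

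The main result is the following theorem of ZFC.

\begin{theorem}\label{thm:main}
Let $\kappa$ be an infinite cardinal such that $\kappa^{<\kappa}=\kappa$, for instance $\kappa=\aleph_0$, and let $P$ be any poset. Then $\Cov(P)\geq\kappa^+$ if and only if at least one of the following holds:
\begin{enumerate}
\item $P$ or $P^*$ embeds a $\kappa^+$-Perles poset;
\item the tree $T(P)$ is not $\kappa$-special.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:galvin}
Galvin's conjecture is equivalent to Rado's conjecture. In particular, Galvin's conjecture is consistent with ZFC if the existence of a supercompact cardinal is.
\end{theorem}

A strongly compact cardinal is in fact enough for Rado's conjecture, and one may have either $2^{\aleph_0}=\aleph_1$ or $2^{\aleph_0}=\aleph_2$ (see \cite{todorcevic1,zhang,honzik}). The same is therefore true of Galvin's conjecture.

When the antichains are small compared with the covering number, the second alternative of Theorem \ref{thm:main} disappears and the first can be made exact.

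\begin{theorem}\label{thm:list}
Let $\mu$ be an infinite regular cardinal and let $\nu>\mu$ be a cardinal such that $\kappa^{<\mu}<\nu$ for every $\kappa<\nu$. Let $P$ be a poset with no antichain of cardinality $\mu$.
\begin{enumerate}
\item For $\nu$ a successor cardinal, $\Cov(P)\geq\nu$ if and only if $P$ or $P^*$ embeds $[\nu]^2$.
\item For $\nu$ a limit cardinal, $\Cov(P)\geq\nu$ if and only if $P$ or $P^*$ embeds a lexicographical sum $\sum_{a\in C}[\nu_a]^2$, where $C$ is a poset of cardinality $\cf(\nu)$ and the $\nu_a$ are distinct infinite successor cardinals with supremum $\nu$. If $\nu$ is regular or $\mu=\aleph_0$, then $C$ can be taken to be a chain.
\end{enumerate}
\end{theorem}

For $\mu=\aleph_0$ the arithmetical hypothesis is void, and this is the theorem of \cite{AP}. Taking $\mu=\aleph_1$ and $\nu=(2^{\aleph_0})^+$, we get a form of Galvin's conjecture which needs no additional axiom.

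\begin{corollary}
If $\Cov(P)>2^{\aleph_0}$, then $P$ has an uncountable antichain or embeds $[\aleph_1]^2$ or its dual. In particular, some subset of $P$ of cardinality $\aleph_1$ has uncountable covering number.
\end{corollary}

\noindent{\bf Comments about the hypotheses.} The arithmetical hypotheses are optimal. We show in Subsection \ref{sub:sharp} that the equivalence in Theorem \ref{thm:main} fails for every infinite $\kappa$ with $\kappa^{<\kappa}>\kappa$, and that the one in Theorem \ref{thm:list} fails whenever $\kappa^{<\mu}\geq\nu$ for some $\kappa<\nu$.

Both alternatives of Theorem \ref{thm:main} are needed: $[\kappa^+]^2$ satisfies only the first, and an antichain of cardinality $\kappa^+$ only the second. For $\kappa=\aleph_0$, the second cannot be replaced in ZFC by any list of posets of cardinality $\aleph_1$, since Rado's conjecture is not provable. In Theorem \ref{thm:list}, $C$ cannot always be a chain: for $\mu>\aleph_0=\cf(\nu)$, consider a direct sum of countably many posets $[\nu_a]^2$.

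Our proof shows that the analogues of the two conjectures for $\kappa$ chains are equivalent when $\kappa^{<\kappa}=\kappa$ (Corollary \ref{cor:reflection}). It leaves the other cardinals open.

\begin{problem}
Does Corollary \ref{cor:reflection} hold when $\kappa^{<\kappa}>\kappa$?
\end{problem}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:galvin}}

We write $x\parallel y$ if neither $x\leq y$ nor $y\leq x$. These pairs are the edges of the \emph{incomparability graph} $\Inc(P)$, whose chromatic number is $\Cov(P)$. We set $\up x:=\{y\in V:x\leq y\}$ and $\dn x:=\{y\in V:y\leq x\}$.

\subsection{The easy direction}

Each alternative of Theorem \ref{thm:main} implies $\Cov(P)\geq\kappa^+$, by the next lemma. Its first item is the argument of Perles.

\begin{lemma}\label{lem:easy}
\begin{enumerate}
\item A $\nu$-Perles poset has covering number $\nu$ and contains a chain of cardinality $\nu$.
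\item If $\Cov(P)\leq\kappa$, then $T(P)$ is $\kappa$-special.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that fewer than $\nu$ chains cover the poset. As $\nu$ is regular, for each $\alpha$ one of them contains $p(\alpha,\beta)$ for unboundedly many $\beta$. The same chain serves two ordinals $\alpha<\alpha'$. It then contains elements $p(\alpha',\beta')$ and $p(\alpha,\beta)$ with $\beta'<\beta$, and these are incomparable by (P1), a contradiction. By (P2), the elements $p(\alpha,\alpha+1)$ with $\alpha$ a limit ordinal form a chain.

(2) Partition $P$ into chains indexed by $\kappa$, and send $t\in T(P)$ to the index of the chain containing its last term.
\end{proof}

\subsection{The main direction}

If $\kappa^{<\kappa}=\kappa$, then $\kappa$ is regular. So the remaining implication of Theorem \ref{thm:main} is the case $\mu=\kappa$ of the following result, which will also yield Theorem \ref{thm:list}.

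\begin{theorem}\label{thm:reduction}
Let $\mu\leq\kappa$ be infinite cardinals with $\mu$ regular and $\kappa^{<\mu}=\kappa$. If $\Cov(P)>\kappa$ and $T(P)$ is $\mu$-special, then $P$ or $P^*$ embeds a $\kappa^+$-Perles poset.
\end{theorem}

Its proof starts from a reduction lemma valid for all graphs. If $G$ is a graph on $V$ and $x\in A\subseteq V$, let $K(A,x)$ be the connected component of $x$ in the graph induced on $A$. As usual, $H(\theta)$ is the collection of sets of hereditary cardinality less than $\theta$.

\begin{lemma}\label{lem:model}
Let $\mu$ and $\kappa$ be as in Theorem \ref{thm:reduction}, and let $G$ be a graph on $V$ with chromatic number greater than $\kappa$. Let $\theta>\kappa$ be regular, with $G\in H(\theta)$, and let $r\in H(\theta)$. Then there are an elementary submodel $M$ of $(H(\theta),\in)$ and a vertex $x\in V\setminus M$ such that:
\begin{enumerate}[\rm(M1)]
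\item $\kappa\cup\{\kappa,G,r\}\subseteq M$;
\item every sequence of length less than $\mu$ of elements of $M$ belongs to $M$;
\item if $A\in M$ and $x\in A\subseteq V$, then $K(A,x)\in M$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a countable set of Skolem functions for $H(\theta)$. A \emph{program} is a sequence $\pi:=(\pi_i)_{i\leq\gamma}$ of instructions, with $\gamma<\mu$. Run on a vertex $x$, it computes successive values $v_i(x)\in H(\theta)$. The instruction $\pi_i$ is of one of four kinds.
\begin{enumerate}[(a)]
\item It names an element $c$ of $\kappa\cup\{\kappa,G,r\}$. Then $v_i(x):=c$.
\item It names an $n$-ary Skolem function $h$ and indices $j_1,\dots,j_n<i$. Then $v_i(x):=h(v_{j_1}(x),\dots,v_{j_n}(x))$.
\item It names a sequence $(j_\xi)_{\xi<\delta}$ of indices below $i$, with $\delta<\mu$. Then $v_i(x):=(v_{j_\xi}(x))_{\xi<\delta}$.
\item It names an index $j<i$. If $x\in v_j(x)\subseteq V$, then $v_i(x):=K(v_j(x),x)$. Otherwise the program \emph{fails} on $x$.
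\end{enumerate}
If $\pi$ does not fail on $x$, its \emph{output} on $x$ is $v_\gamma(x)$. Let $M_x$ be the set of all outputs on $x$. Since $\mu$ is regular, fewer than $\mu$ programs can be concatenated, after a shift of indices, and followed by one more instruction. Hence $M_x$ is closed under the Skolem functions and satisfies (M1), (M2) and (M3). It remains to find $x$ such that $x\notin M_x$.

For a program $\pi$, let $V_\pi$ be the set of vertices $x$ on which $\pi$ has output $x$. This set is independent. Indeed, let $x\neq y$ be in $V_\pi$, and let $i$ be least such that $v_i(x)\neq v_i(y)$. The instruction $\pi_i$ must be of kind (d), since the other kinds depend only on the earlier values. So $x$ and $y$ lie in distinct components of the same set $v_j(x)=v_j(y)$, and they are not adjacent.

As $\kappa^{<\mu}=\kappa$, there are $\kappa$ instructions and $\kappa$ programs. Thus the sets $V_\pi$ do not cover $V$, and a vertex $x$ outside their union satisfies $x\notin M_x$.
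\end{proof}

We complete the proof of Theorem \ref{thm:reduction} in Section \ref{sec:reduction}. Before that, we derive Theorem \ref{thm:galvin} from Theorem \ref{thm:main}.

\subsection{Proof of Theorem \ref{thm:galvin}}

By \cite[Theorem 6]{todorcevic1}, Rado's conjecture is equivalent to the statement that a tree is special whenever all its subsets of cardinality at most $\aleph_1$ are special. So it suffices to take $\kappa=\aleph_0$ and $\lambda=\aleph_1$ in the following.

\begin{corollary}\label{cor:reflection}
Let $\kappa$ be infinite with $\kappa^{<\kappa}=\kappa$, and let $\lambda>\kappa$ be a cardinal. The following are equivalent.
\begin{enumerate}
\item[\rm(G)] A poset has covering number at most $\kappa$ whenever all its subsets of cardinality at most $\lambda$ do.
\item[\rm(R)] A tree is $\kappa$-special whenever all its subsets of cardinality at most $\lambda$ are.
\end{enumerate}
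\end{corollary}

\begin{proof}
Assume (R), and let $P$ be a poset whose subsets of cardinality at most $\lambda$ have covering number at most $\kappa$. The antichains of $P$ have cardinality at most $\kappa$ and, by Lemma \ref{lem:easy}, neither $P$ nor $P^*$ embeds a $\kappa^+$-Perles poset. Let $X\subseteq T(P)$ with $|X|\leq\lambda$. The terms of the members of $X$ form a subset $Q$ of $P$ of cardinality at most $\lambda$. As $X\subseteq T(Q)$, Lemma \ref{lem:easy} shows that $X$ is $\kappa$-special. By (R), $T(P)$ is $\kappa$-special, and Theorem \ref{thm:main} gives $\Cov(P)\leq\kappa$.

The converse is well known. Let $T$ be a tree and let $\lhd$ be any linear order on its nodes. For $\alpha$ at most the height of $t$, let $t(\alpha)$ be the node of height $\alpha$ below or equal to $t$. If $s$ and $t$ are incomparable in $T$, set $s\prec t$ when $s(\alpha)\lhd t(\alpha)$ for the least $\alpha$ with $s(\alpha)\neq t(\alpha)$. Then $\prec$ is a strict partial order whose chains are exactly the antichains of $T$, and (G) for this poset is (R) for $T$.
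\end{proof}

\section{Proof of Theorem \ref{thm:reduction}}\label{sec:reduction}

Let $f:T(P)\to\mu$ witness that $T(P)$ is $\mu$-special. Let $S(P)$ be the set of all sequences of pairwise incomparable elements of $P$, of any ordinal length, including $0$. Take a regular $\theta>\kappa$ such that the power sets of $V$ and of $S(P)$ belong to $H(\theta)$. Apply Lemma \ref{lem:model} to $G:=\Inc(P)$ and $r:=(P,f)$, and fix the resulting $M$ and $x$. Set
$$\U:=\{A\in M:x\in A\subseteq V\}.$$

By (M1), a member of $M$ of cardinality at most $\kappa$ is a subset of $M$. The antichains of $P$ have cardinality at most $\mu$, since $T(P)$ has no chain of cardinality $\mu^+$. Hence all terms of a sequence in $S(P)\cap M$ belong to $M$.

The theorem follows at once from the next two lemmas.

\begin{lemma}\label{lem:comparable}
There is $A\in\U$ such that $x$ is comparable to every element of $A\cap M$.
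\end{lemma}

\begin{lemma}\label{lem:perles}
If $A\in\U$ and $x$ is comparable to every element of $A\cap M$, then $P$ or $P^*$ embeds a $\kappa^+$-Perles poset.
\end{lemma}

\subsection{Proof of Lemma \ref{lem:comparable}}

If $u\in S(P)$ extends $s$, let $u-s$ be the set of terms of $u$ which come after $s$. For $s\in S(P)$, $i<\mu$ and $X\subseteq V$, set
$$T(s,i,X):=\{u\in T(P):u\text{ properly extends }s,\ f(u)=i,\ u-s\subseteq X\}.$$

A \emph{condition} is a pair $(s,W)$ such that $s\in S(P)\cap M$, $W\in\U$, and every element of $W$ is incomparable to every term of $s$. In particular, $x$ is incomparable to every term of $s$. A condition $(s',W')$ \emph{refines} $(s,W)$ if $s'$ extends $s$, $s'-s\subseteq W$ and $W'\subseteq W$. This relation is transitive. A sequence of fewer than $\mu$ conditions, each refining the earlier ones, has a common refinement: take the union of the sequences and the intersection of the sets, which belong to $M$ by (M2).

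The first claim is a diagonalization in the manner of Kurepa.

\begin{claim}\label{claim:diagonal}
There are a condition $(s,W)$ and $i<\mu$ such that:
\begin{enumerate}[\rm(a)]
\item for every $u\in T(s,i,W)\cap M$, some element of $u-s$ is comparable to $x$;
\item for every $W'\in\U$ with $W'\subseteq W$, the set $T(s,i,(W'\cap M)\cup\{x\})$ has a member with last term $x$.
\end{enumerate}
\end{claim}

\begin{proof}
Suppose not. We define conditions $(s_i,W_i)$ for $i<\mu$, each refining the earlier ones. At step $i$, let $(s,W)$ be a common refinement of the earlier conditions, with $(s,W):=(\emptyset,V)$ if $i=0$. One of (a) and (b) fails for $(s,W)$ and $i$.

\emph{Case 1: some $u$ violates} (a). Let $s_i:=u$, and let $W_i$ be the set of elements of $W$ incomparable to all terms of $u$. This set belongs to $M$ and contains $x$.

\emph{Case 2: otherwise.} Some $W'$ violates (b). Let $(s_i,W_i):=(s,W')$.

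Now let $u$ be the union of the $s_i$, followed by $x$. Then $u\in T(P)$. Let $i:=f(u)$. If Case 1 occurred at step $i$, then $s_i$ is a node of $T(P)$ strictly below $u$ with $f(s_i)=i$, which is impossible. So Case 2 occurred. But $u-s_i\subseteq(W_i\cap M)\cup\{x\}$, so $u$ shows that $W_i$ does not violate (b), a contradiction.
\end{proof}

Fix $s$, $W$ and $i$ as in the claim. Properties (a) and (b) persist if $W$ is replaced by a smaller member of $\U$. Say that $x$ is \emph{approached from below} if every $B\in\U$ has an element $w\in M$ with $w<x$, and define \emph{approached from above} dually. Shrinking $W$ at most twice, we may assume:
\begin{equation}\label{eq:shrink}
\begin{aligned}
&\text{if some }z\in W\cap M\text{ is below }x\text{, then }x\text{ is approached from below;}\\
&\text{if some }z\in W\cap M\text{ is above }x\text{, then }x\text{ is approached from above.}
\end{aligned}
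\end{equation}

Call a set $X\subseteq V$ \emph{large} if $T(s,i,X\cap W)\neq\emptyset$. All parameters of this definition belong to $M$.

\begin{fact}\label{fact:large}
Every member of $\U$ is large. If $X\in M$ is large, then some element of $X$ is comparable to $x$.
\end{fact}

\begin{proof}
For $X\in\U$, apply (b) to $X\cap W$. If $X\in M$ is large, then by elementarity $T(s,i,X\cap W)$ has a member in $M$, to which (a) applies.
\end{proof}

\begin{claim}\label{claim:cone}
Let $z\in V\cap M$ with $z\parallel x$. If $x$ is approached from below, then $\up x\setminus\up z$ is large. If $x$ is approached from above, then $\dn x\setminus\dn z$ is large.
\end{claim}

\begin{proof}
The set $B:=\{w\in V:\up w\setminus\up z\text{ is not large}\}$ belongs to $M$. If the first assertion fails, then $B\in\U$ and there is $w\in B\cap M$ with $w<x$. The set $\up w\setminus\up z$ belongs to $M$ and contains $x$. It is large by Fact \ref{fact:large}, contrary to $w\in B$. The second assertion is dual.
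\end{proof}

Let $A$ be the set of all $y\in V$ for which there is $u\in T(s,i,W)$, with last term $y$, such that every $z\in u-s$ other than $y$ satisfies:
\begin{enumerate}[(i)]
\item if $x$ is approached from below, then $\up y\setminus\up z$ is large;
\item if $x$ is approached from above, then $\dn y\setminus\dn z$ is large.
\end{enumerate}
This definition depends on $x$ only through two truth values, so $A\in M$. By (b), applied to $W$ itself, and Claim \ref{claim:cone}, we have $x\in A$. Thus $A\in\U$.

Suppose that some $y\in A\cap M$ is incomparable to $x$. By elementarity, there is a witness $u\in M$ for $y\in A$. By (a), some $z\in u-s$ is comparable to $x$. We have $z\in W\cap M$, so $z\neq x$, and also $z\neq y$. By symmetry we may suppose that $z<x$. By \eqref{eq:shrink} and (i), the set $X:=\up y\setminus\up z$ is large. It belongs to $M$, so by Fact \ref{fact:large} some $w\in X$ is comparable to $x$. If $w\leq x$, then $y\leq x$, contrary to $y\parallel x$. If $x\leq w$, then $z\leq w$, contrary to $w\in X$. This contradiction proves Lemma \ref{lem:comparable}. \qed

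\subsection{Proof of Lemma \ref{lem:perles}}

The idea of playing the connectedness of the incomparability graph against the directedness of the order comes from \cite{AP}. Claim \ref{claim:impure} below corresponds to the impurity of final segments used there.

Let $K:=K(A,x)$. By (M3), $K\in\U$. By elementarity, any two elements of $K\cap M$ are joined by a path of $\Inc(P)$ lying in $K\cap M$. Every element of $K\cap M$ is strictly below or strictly above $x$, and no edge of $\Inc(P)$ joins an element below $x$ to an element above $x$. So all of $K\cap M$ lies on one side of $x$. Replacing $P$ by $P^*$ if necessary, we may suppose that
\begin{equation}\label{eq:above}
w<x\quad\text{for all }w\in K\cap M.
\end{equation}
Call $X\subseteq K$ \emph{bounded} if there is $b\in K$ such that $w<b$ for all $w\in X$.

\begin{claim}\label{claim:directed}
Every subset of $K$ of cardinality at most $\kappa$ is bounded. Hence so is every union of at most $\kappa$ bounded sets.
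\end{claim}

\begin{proof}
Otherwise there is an unbounded set $X\in M$ with $|X|\leq\kappa$. Then $X\subseteq K\cap M$, so $x$ bounds $X$ by \eqref{eq:above}.
\end{proof}

\begin{claim}\label{claim:impure}
For every $a\in K$ there is $b\in K$ such that the set $I(a,b):=(K\cap\up a)\setminus\up b$ is unbounded.
\end{claim}

\begin{proof}
Otherwise there is a counterexample $a\in K\cap M$. By \eqref{eq:above}, $K\cap\up a\in\U$, so $L:=K(K\cap\up a,x)$ belongs to $M$. Let $L_n$ be the set of elements at distance at most $n$ from $x$ in the graph induced on $L$. The set $L_0=\{x\}$ is bounded by Claim \ref{claim:directed}. Suppose that $b$ bounds $L_n$. An element $w$ of $L_{n+1}$ is equal or incomparable to some element of $L_n$, so $b\not\leq w$. Thus $L_{n+1}\subseteq I(a,b)$, and $L_{n+1}$ is bounded by the choice of $a$.

By Claim \ref{claim:directed}, $L=\bigcup_nL_n$ is bounded. By elementarity it has a bound $b\in K\cap M$. Then $x<b$, contrary to \eqref{eq:above}.
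\end{proof}

By recursion on $\beta<\kappa^+$, we choose in $K$ elements $a_\beta$, $b_\beta$ and $p(\alpha,\beta)$ for $\alpha<\beta$. By Claim \ref{claim:directed}, take $a_\beta$ strictly above all elements chosen at earlier stages. By Claim \ref{claim:impure}, take $b_\beta$ such that $I(a_\beta,b_\beta)$ is unbounded. For each $\alpha<\beta$, take $p(\alpha,\beta)$ in the unbounded set $I(a_\alpha,b_\alpha)$ such that $p(\alpha,\beta)\not<a_\beta$.

If $\beta<\alpha'$, then $p(\alpha,\beta)<a_{\alpha'}\leq p(\alpha',\beta')$, which is (P2). Suppose now that $p(\alpha,\beta)\leq p(\alpha',\beta')$. If $\beta'<\beta$, then
$$p(\alpha,\beta)\leq p(\alpha',\beta')<a_\beta,$$
contrary to the choice of $p(\alpha,\beta)$. If $\alpha'<\alpha$, then
$$b_{\alpha'}<a_\alpha\leq p(\alpha,\beta)\leq p(\alpha',\beta'),$$
contrary to $p(\alpha',\beta')\in I(a_{\alpha'},b_{\alpha'})$. So (P1) holds, and in particular the elements $p(\alpha,\beta)$ are distinct. This proves Lemma \ref{lem:perles}, and with it Theorem \ref{thm:reduction}. \qed

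\section{Proof of Theorem \ref{thm:list}}

The posets listed in the theorem have covering number at least $\nu$ by Lemma \ref{lem:easy}. For the converse, observe that if a poset $R$ has no antichain of cardinality $\mu$, then the map sending a sequence to its length shows that $T(R)$ is $\mu$-special. So Theorem \ref{thm:reduction} is available for all such posets. We suppose from now on that $\Cov(P)\geq\nu$.

\subsection{Proof of (1) of Theorem \ref{thm:list}}

Write $\nu=\kappa^+$. Then $\mu\leq\kappa$ and $\kappa^{<\mu}=\kappa$. The following fact is an instance of the Erd\H{o}s--Rado theorem \cite{erdos-rado}, but it can also be read off from what precedes.

\begin{fact}\label{fact:chain}
A poset $R$ of cardinality $\nu$ with no antichain of cardinality $\mu$ contains a chain of cardinality $\nu$.
\end{fact}

\begin{proof}
This is clear if $\Cov(R)\leq\kappa$. Otherwise apply Theorem \ref{thm:reduction} and Lemma \ref{lem:easy}.
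\end{proof}

By Theorem \ref{thm:reduction} and duality, we may suppose that $P$ contains a $\nu$-Perles poset with elements $p(\alpha,\beta)$. As in \cite{AP}, we obtain $[\nu]^2$ from a chain of ideals.

By Fact \ref{fact:chain}, each set $\{p(\alpha,\beta):\alpha<\beta<\nu\}$, with $\alpha$ fixed, contains a chain $C_\alpha$ of cardinality $\nu$. By (P1), this chain increases with $\beta$, so it has order type $\nu$. Let $J_\alpha$ be the initial segment of $P$ generated by $C_\alpha$, and set $\alpha\unlhd\alpha'$ if $J_\alpha\subseteq J_{\alpha'}$. By (P1), $\alpha\unlhd\alpha'$ implies $\alpha\leq\alpha'$. So $\unlhd$ is a partial order on $\nu$.

Suppose that it has an antichain $D$ of cardinality $\mu$. For distinct $\alpha,\alpha'\in D$, the set $C_\alpha\cap J_{\alpha'}$ is a proper initial segment of $C_\alpha$. As $\mu<\nu$ and $\nu$ is regular, there is $c_\alpha\in C_\alpha$ outside all the $J_{\alpha'}$ with $\alpha'\in D\setminus\{\alpha\}$. The $c_\alpha$ form an antichain of cardinality $\mu$ in $P$, which is excluded. Hence Fact \ref{fact:chain} gives a strictly increasing sequence $(\alpha_\xi)_{\xi<\nu}$ such that $J_{\alpha_\xi}$ increases with $\xi$.

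Well-order the pairs $(\xi,\eta)\in[\nu]^2$ by comparing first $\eta$ and then $\xi$. Each pair has at most $\kappa$ predecessors. We can therefore choose recursively $e(\xi,\eta):=p(\alpha_\xi,\beta_{\xi,\eta})$ so high in $C_{\alpha_\xi}$ that, for every earlier pair $(\xi',\eta')$,
\begin{enumerate}[(i)]
\item $\beta_{\xi',\eta'}<\beta_{\xi,\eta}$;
\item if $\xi'\leq\xi$, then $e(\xi',\eta')\leq e(\xi,\eta)$.
\end{enumerate}
By (ii), $e$ is order preserving on $[\nu]^2$. Conversely, if $e(\xi',\eta')\leq e(\xi,\eta)$, then (P1) gives $\xi'\leq\xi$ and $\beta_{\xi',\eta'}\leq\beta_{\xi,\eta}$, so $\eta'\leq\eta$ by (i). Thus $e$ is an embedding. \qed

\subsection{Proof of (2) of Theorem \ref{thm:list}}

Since $\mu$ is regular, $(\kappa^{<\mu})^{<\mu}=\kappa^{<\mu}$ for every $\kappa\geq\mu$. So the cardinals $\kappa\geq\mu$ with $\kappa^{<\mu}=\kappa$ are cofinal in $\nu$, and item (1) applies to their successors. Replacing $P$ by $P^*$ if necessary, we may suppose that $P$ embeds $[\rho]^2$ for cofinally many cardinals $\rho<\nu$, and hence for all of them.

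For nonempty $X,Y\subseteq V$, write $X<Y$, or $X\parallel Y$, if this relation holds between every element of $X$ and every element of $Y$. The pair $X,Y$ is \emph{homogeneous} if $X<Y$, $Y<X$ or $X\parallel Y$.

Let $Q$ be a copy of $[\rho]^2$ in $P$, with $\rho$ regular and uncountable. A \emph{tail} of $Q$ is the image of a set $\{(\alpha,\beta):\gamma\leq\alpha<\beta<\rho\}$ with $\gamma<\rho$. Tails are again copies of $[\rho]^2$, and an intersection of fewer than $\rho$ tails is a tail. Every nonempty final segment of $Q$ contains a tail. Hence every initial or final segment of $Q$ either contains a tail or is disjoint from a tail. Applied to $Q\cap\up z$ and $Q\cap\dn z$, this shows that each singleton $\{z\}\subseteq V$ forms a homogeneous pair with some tail of $Q$.

Let $\lambda:=\cf(\nu)$. Choose infinite successor cardinals $\nu_a<\nu$, for $a<\lambda$, with supremum $\nu$, such that $\nu_a>\sum_{b<a}\nu_b$, and such that $\nu_0>\lambda$ if $\nu$ is singular. By the preceding paragraph, we can choose recursively copies $Q_a$ of $[\nu_a]^2$ in $P$ such that
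\begin{equation}\label{eq:homogeneous}
\text{the pair }\{z\},Q_a\text{ is homogeneous for all }z\in Q_{<a}:=\textstyle\bigcup_{b<a}Q_b.
\end{equation}

\emph{Case 1: $\nu$ is singular.} Let $b<a$. The elements of $Q_b$ below $Q_a$ form an initial segment of $Q_b$, and those above $Q_a$ form a final segment. By \eqref{eq:homogeneous}, some tail of $Q_b$ therefore forms a homogeneous pair with $Q_a$. Since $\lambda<\nu_b$, a single tail $Q'_b$ does so for all $a>b$. Any two of the $Q'_b$ form a homogeneous pair, so their union is a lexicographical sum indexed by a poset $C$ of cardinality $\lambda$.

If $\mu=\aleph_0$, then $C$ has no infinite antichain. By the Erd\H{o}s--Dushnik--Miller theorem $\lambda\to(\lambda,\aleph_0)^2$ \cite{dushnik-miller}, it contains a chain of cardinality $\lambda$, and we restrict the sum to that chain.

\emph{Case 2: $\nu$ is regular.} For each $a<\nu$ of cofinality $\mu$, let $Z_a$ be a maximal antichain of the possibly empty set $\{z\in Q_{<a}:\{z\}\parallel Q_a\}$. As $|Z_a|<\mu$, we have $Z_a\subseteq Q_{<g(a)}$ for some $g(a)<a$. By Fodor's lemma, $g$ takes a constant value $c$ on a stationary set. Since $|Q_{<c}|^{<\mu}<\nu$, there are a set $C\subseteq\nu$ of cardinality $\nu$ and an antichain $Z$ such that $Z_a=Z$ for all $a\in C$.

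Let $b<a$ be ordinals in $C$ and let $z\in Q_b$. Then $z$ is incomparable to every element of $Z_b=Z_a$. By the maximality of $Z_a$ and by \eqref{eq:homogeneous}, $z$ is either below $Q_a$ or above $Q_a$. Two incomparable elements of $Q_b$ must lie on the same side of $Q_a$. Let $Q'_b$ be the tail of $Q_b$ given by $\gamma=1$. Any two of its elements are both incomparable to the image of $(0,\beta)$ for $\beta$ large enough, so all of $Q'_b$ lies on one side of $Q_a$. Hence the union of the $Q'_b$, for $b\in C$, is a lexicographical sum indexed by a chain of cardinality $\nu$. \qed

\subsection{Optimality of the hypotheses}\label{sub:sharp}

We use the classical construction of Sierpi\'nski \cite{sierpinski}.

\begin{lemma}\label{lem:sharp}
Let $\mu\leq\kappa$ be infinite cardinals with $\kappa^{<\mu}>\kappa$. There is a poset $R$ with $\Cov(R)=\kappa^{<\mu}$ which has no antichain of cardinality $\mu$ and no chain of cardinality $\kappa^+$.
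\end{lemma}

\begin{proof}
Let $\lambda<\mu$ be an infinite cardinal. Order the maps from $\lambda$ to $\kappa$ lexicographically, and consider a sequence of such maps which is either increasing of length $\kappa^+$ or decreasing of length $\lambda^+$. By induction on $\gamma\leq\lambda$, the restrictions of its terms to $\gamma$ are eventually constant. At a successor step, the new coordinate is eventually monotone, hence eventually constant. At a limit step, we use that the length is regular and greater than $\lambda$. So no such sequence is strictly monotone.

Let $R_\lambda$ be this set of maps, ordered by the intersection of the lexicographical order with a well-ordering. By the above, its chains have cardinality at most $\kappa$ and its antichains have cardinality at most $\lambda$. Let $R$ be the lexicographical sum of the $R_\lambda$ along the chain of infinite cardinals $\lambda<\mu$. Its antichains have cardinality less than $\mu$ and its chains have cardinality at most $\kappa$. As $|R|=\kappa^{<\mu}>\kappa$, we get $\Cov(R)=\kappa^{<\mu}$.
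\end{proof}

If $\kappa^{<\kappa}>\kappa$, apply the lemma with $\mu=\kappa$. Then $\Cov(R)\geq\kappa^+$, while $T(R)$ is $\kappa$-special and, by Lemma \ref{lem:easy}, neither $R$ nor $R^*$ embeds a $\kappa^+$-Perles poset. So the equivalence in Theorem \ref{thm:main} fails for $\kappa$.

If $\mu<\nu$ and $\kappa^{<\mu}\geq\nu$ for some $\kappa<\nu$, we may suppose that $\kappa\geq\mu$. Then $R$ has no antichain of cardinality $\mu$ and $\Cov(R)\geq\nu$. Each poset listed in Theorem \ref{thm:list} has a chain of cardinality $\kappa^+$, so it embeds in neither $R$ nor $R^*$. Thus the equivalence in Theorem \ref{thm:list} fails for $\mu$ and $\nu$.

\end{document}
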